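\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defprop}[theorem]{Definition-Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem*{convention}{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),font=\normalfont}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
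\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\height}{ht}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{On the Jordan property and global $F$-regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite groups acting on globally $F$-regular projective varieties satisfy Jordan's theorem, in the form given to it by Larsen and Pink, with constants that depend on the dimension alone. There is no restriction on the characteristic or on the singularities. As applications, we obtain the Jordan property for the fundamental groups of their smooth loci and of graded strongly $F$-regular singularities, as well as a uniform bound on their degree of irrationality. Everything follows from a structure theorem: such a variety is equivariantly birational to a tower of fibrations of bounded degree, and every Frobenius splitting descends along the tower.
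\end{abstract}
\maketitle

\section{Introduction}

Jordan's theorem says that a finite subgroup of $\GL_n(\mathbb{C})$ is abelian up to an index bounded in terms of $n$. One of the best-known consequences of the boundedness of Fano varieties is that the same holds for finite groups acting on complex varieties of Fano type of dimension $n$. It also holds for the local fundamental groups of complex klt singularities \cite{PS,Birkar,BFMS}. In positive characteristic, the role of varieties of Fano type is played by the globally $F$-regular varieties of Smith \cite{Smith,SS}, whose cones are the graded strongly $F$-regular singularities. Do they obey Jordan's theorem with a constant depending only on the dimension? The complex proof needs resolution of singularities, the Minimal Model Program, and the Borisov--Alexeev--Borisov theorem, and none of these is available in that generality. We show that the answer is nevertheless affirmative.

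The proof runs on Frobenius alone. We use Cartier maps to cut a variety into a tower of pieces of bounded degree, and then apply the linear theorem to one piece at a time. Here is the outcome in its simplest form.

\begin{mainthm}[Tame version, cf.\ Theorem~\ref{thm.Jordan}, Corollary~\ref{cor.SmoothLocus}]
Let $X$ be a globally $F$-regular projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$. Let $G$ be either
\begin{enumerate}
\item a finite group of automorphisms of $X$ of order prime to $p$, or
\item the \'etale fundamental group of the smooth locus of $X$.
\end{enumerate}
Then $G$ has a normal abelian subgroup generated by $n$ elements whose index is bounded in terms of $n$ only.
\end{mainthm}

The full statement allows $p$ to divide $|G|$. Before giving it, we recall what was known and where the difficulty lies.

\begin{convention}
Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and an unadorned tensor product is taken over $k$. The letters $q=p^e$, $q_0$, $q_1$ denote positive powers of $p$. A \emph{$q^{-1}$-linear map} on a ring is an additive self-map $\chi$ with $\chi(a^qb)=a\chi(b)$. A normal projective variety $X$ is \emph{globally $F$-regular} if, for every effective Weil divisor $B$, the map $\sO_X\to F^e_*\sO_X(B)$ splits for some $e>0$. We write $|G|_p$ for the order of a Sylow $p$-subgroup of a finite group $G$. A \emph{$p'$-group} is a finite group of order prime to $p$.
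\end{convention}

\subsection{Earlier work}
In characteristic zero, Prokhorov and Shramov \cite{PS} derived the uniform Jordan property of rationally connected varieties from the boundedness of terminal Fano varieties, which Birkar then proved \cite{Birkar}. Braun, Filipazzi, Moraga, and Svaldi \cite{BFMS} extended it to the fundamental groups of log Fano pairs and of klt singularities.

In characteristic $p$, the groups $\mathrm{SL}_2(\mathbb{F}_q)$ show that the bound must involve $|G|_p$. The right linear statement is due to Brauer--Feit and Larsen--Pink \cite{LP}; see Theorem~\ref{thm.LP}. Hu \cite{Hu} proved its analog for the automorphism group of any one projective variety, with constants depending on that variety. Chen and Shramov \cite{CS} treated birational automorphisms of surfaces. For abelian groups of prime power order acting on smooth varieties, Koll\'ar and Zhuang \cite{KZ} bounded the rank in terms of the dimension and $\chi(\sO_X)$.

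On the local side, Carvajal-Rojas, Schwede, and Tucker \cite{CRST} showed that the fundamental group of a strongly $F$-regular singularity is finite, of order prime to $p$ and at most the reciprocal of the $F$-signature. It has also been shown that globally $F$-regular Fano varieties form a bounded family once their global $F$-signature is bounded below \cite{EffBound}. Both bounds degenerate as the $F$-signature tends to zero, as it does already for toric varieties of a fixed dimension. To our knowledge, no Jordan bound in terms of the dimension alone was known for $n\geq 3$.

\subsection{Outline of the paper}
Our starting point is the termination of adjunction, an idea going back to Castelnuovo and Enriques. We keep adding the canonical class to an invariant linear system until it stops separating tangent vectors. The last system has a small Seshadri constant at the generic point.

Over $\mathbb{C}$, a small Seshadri constant forces a fibration by subvarieties of bounded degree. This is due to Nakamaye \cite{Nakamaye} and Hwang--Keum \cite{HK}, and was made precise by Ambro--Ito \cite{AI}. Their proofs rest on the differentiation lemma of Ein--K\"uchle--Lazarsfeld \cite{EKL}, and in characteristic $p$ the conclusion is false (Example~\ref{ex.Hermitian}).

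In Sections~\ref{sec.Harnack} and \ref{sec.Fibration}, which are the core of the paper, we recover the conclusion for graded linear series that are preserved by a Cartier map. We keep the strategy of looking for a gap in a chain of base loci. Differentiation is replaced by a Harnack-type inequality for multiplicities, which we prove with the Frobenius roots of \cite{BMS}.

A second difficulty is that the base of the fibration must again have a negative canonical class for the process to continue. The fibration is only a rational map, and a priori it may be inseparable. We show that every Cartier map preserving the series descends to the base anyway (Proposition~\ref{pro.Compatibility}). In Section~\ref{sec.Adjunction} this yields the following.

\begin{theoremA}[Theorem~\ref{thm.Tower}]
For every $n$ there is a constant $C_n$, independent of $k$, with the following property. Let $G$ be a finite group of automorphisms of a globally $F$-regular projective variety $X$ of dimension $n$. Then there is a tower of $G$-stable subfields
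\[
k(X)=L_0\supsetneq L_1\supsetneq\cdots\supsetneq L_\ell=k,\qquad \ell\leq n,
\]
each preserved by all maps $F^e_*\sO_X\to\sO_X$, such that $L_i$ is $G$-equivariantly the function field of a projective $L_{i+1}$-variety of degree at most $C_n$ in a projective space of dimension at most $C_n$.
\end{theoremA}

In particular, $X$ admits a generically finite dominant rational map to $\bP^n$ of degree at most $C_n^n$. In Section~\ref{sec.Jordan} we climb the tower to find a valuation fixed by a subgroup of small index.

\begin{mainthm}[Theorem~\ref{thm.Jordan}, Corollaries~\ref{cor.SmoothLocus} and \ref{cor.Graded}]
For every $n$ there is a constant $J_n$, independent of $k$, such that the following statements hold.
\begin{enumerate}
\item Every finite group $G$ of automorphisms of an $n$-dimensional globally $F$-regular projective variety has an abelian $p'$-subgroup, generated by $n$ elements, of index at most $J_n\,|G|_p^{4n}$.
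\item The \'etale fundamental group of the smooth locus of such a variety has an abelian subgroup, generated by $n$ elements, of index at most $J_n$.
\item The same holds for the regular locus of the completion of an $n$-dimensional positively graded strongly $F$-regular $k$-algebra.
\end{enumerate}
\end{mainthm}

We do not settle the case of strongly $F$-regular singularities without a grading; see Question~\ref{que.Local}.

\section{Cartier Maps, Convex Bodies, and Linear Groups}

We collect here the known results that we need.

\begin{setting}\label{set.Field}
Let $L/k$ be a finitely generated field of transcendence degree $d\geq 1$, with a separating transcendence basis $x_1,\dots,x_d$. Let $\Omega\supset k$ be an $F$-finite field and set $A\coloneqq L\otimes\Omega$. This is a regular $F$-finite domain. For a prime $\p\subset A$ with residue field $\kappa(\p)$, we have $\height\p+\trdeg_\Omega\kappa(\p)=d$. We write $\ord_\p$ for the $\p A_\p$-adic order on the regular local ring $A_\p$, which is a valuation.
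\end{setting}

\begin{lemma}\label{lem.Cartier}
Work in Setting~\ref{set.Field}. Let $\chi$ and $\tau$ be nonzero $q^{-1}$-linear maps on $L$ and $\Omega$, and set $\Phi\coloneqq\chi\otimes\tau$. Let $\p\subset A$ be a prime and $h\in A$.
\begin{enumerate}
\item $\Phi$ is surjective. For an ideal $\mathfrak a\subset A_\p$, we have $\Phi(hA_\p)\subset\mathfrak a$ if and only if $h\in\mathfrak a^{[q]}$.
\item The ideal $\Phi(hA)$ is generated by the elements $\Phi\big(h\cdot(x^\alpha\otimes\omega)\big)$ with $0\leq\alpha_i<q$ and $\omega\in\Omega$.
\item If $\ord_\p h\geq dq$, then $h\in\p^{[q]}A_\p$. If $\ord_\p h\geq (j+d)q$, then $\Phi(hA_\p)\subset\p^jA_\p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $k$ is perfect, $F^e_*A=F^e_*L\otimes F^e_*\Omega$. This is a free $A$-module, generated by the elements $x^\alpha\otimes\omega$, which gives (b). The maps $\chi$ and $\tau$ generate $\Hom_L(F^e_*L,L)$ and $\Hom_\Omega(F^e_*\Omega,\Omega)$ over $F^e_*L$ and $F^e_*\Omega$. Hence $\Phi$ generates $\Hom_A(F^e_*A,A)$ over $F^e_*A$. Applying this to the coordinate projections of a basis gives (a). Part (c) follows from (a) and the pigeonhole principle, as $\p A_\p$ has at most $d$ generators.
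\end{proof}

\begin{theorem}[{Kaveh--Khovanskii \cite[Theorem 1.6]{KK}}]\label{thm.KK}
Let $\Gamma\subset\bZ_{>0}\times\bN^c$ be a semigroup that generates $\bZ^{1+c}$ as a group. Let $\Delta$ be the closed convex hull of $\{\beta/m\mid(m,\beta)\in\Gamma\}$, and let $Q$ be a compact convex subset of the interior of $\Delta$. Then, for all $m\gg0$, we have $(m,\beta)\in\Gamma$ for every $\beta\in\bZ^c\cap mQ$.
\end{theorem}

\begin{lemma}\label{lem.Cube}
A compact convex subset of $[0,M]^c$ of volume at least $\theta M^c>0$ contains in its interior a translate of the cube $[0,\theta M/(2c^2)]^c$.
\end{lemma}
\begin{proof}
The volume of a convex body is at most its inradius times its surface area. The surface area is at most that of $[0,M]^c$, namely $2cM^{c-1}$. So the body contains a ball of radius $\theta M/(2c)$.
\end{proof}

\begin{theorem}[{Larsen--Pink \cite[Theorem 0.4]{LP}}]\label{thm.LP}
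For every $m$ there is a constant $J'(m)$, independent of $k$, such that every finite subgroup $G\subset\GL_m(k)$ has a normal abelian $p'$-subgroup of index at most $J'(m)\,|G|_p^3$.
\end{theorem}

\section{Cartier Series and a Harnack Inequality}\label{sec.Harnack}

We work in Setting~\ref{set.Field} throughout this section.

\begin{definition}[Cartier series]\label{def.CartierSeries}
Let $V_1,V_2,\dots$ be finite-dimensional $k$-subspaces of $L$. A $q^{-1}$-linear map $\chi$ on $L$ \emph{preserves} $V_\bullet$ if $\chi(V_{qm})\subset V_m$ for all $m\geq1$. We call $V_\bullet$ a \emph{Cartier series} if:
\begin{enumerate}
\item $1,x_1,\dots,x_d\in V_1$ and $V_iV_j\subset V_{i+j}$ for all $i,j$;
\item $L$ is the field of fractions of $\bigcup_mV_m$;
\item some nonzero $p^{-1}$-linear map $\phi$ on $L$ preserves $V_\bullet$.
\end{enumerate}
\end{definition}

Note that the $V_m$ increase with $m$, and that each $\phi^e$ is nonzero and preserves $V_\bullet$. The model to keep in mind is $V_m=H^0(X,\sO_X(mD))$ for an effective very ample divisor $D$ on an $F$-split variety $X$. Fix a Cartier series from now on.

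\begin{definition}[Closeness]
Let $\m,\p\subset A$ be primes and $t\geq1$ be an integer. We say that $\p$ is \emph{$t$-close to $\m$} if, for all $m\geq1$, every $s\in V_m\otimes\Omega$ with $\ord_\m s>tm$ lies in $\p$. We set $\lambda=\lambda(t)\coloneqq(d+1)(t+1)$.
\end{definition}

The next result turns plain vanishing into vanishing to high order.

\begin{proposition}[Harnack inequality]\label{pro.Harnack}
Suppose that $\p$ is $t$-close to $\m$. If $0\neq s\in V_m\otimes\Omega$ satisfies $\ord_\m s>\lambda m$, then $\ord_\p s\geq(\ord_\m s)/\lambda$.
\end{proposition}
\begin{proof}
Set $\mu\coloneqq\ord_\m s$ and $j\coloneqq\lceil\lambda q/\mu\rceil$. For $q\gg0$ we have $jm\leq q$. Let $\Phi\coloneqq\phi^e\otimes\tau$ be as in Lemma~\ref{lem.Cartier}. Since $s^j\cdot(x^\alpha\otimes\omega)\in V_{(d+1)q}\otimes\Omega$, the ideal $\Phi(s^jA)$ is generated by elements of $V_{d+1}\otimes\Omega$. Since $\ord_\m s^j\geq\lambda q$, these elements have order at least $\lambda-d>t(d+1)$ at $\m$. By closeness they lie in $\p$. Hence $s^j\in\p^{[q]}A_\p$, and so $j\ord_\p s\geq q$. Now let $q\to\infty$.
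\end{proof}

\begin{corollary}[Transitivity]\label{cor.Transitivity}
If $\n$ is $t$-close to $\m$ and $\p$ is $t$-close to $\n$, then $\p$ is $\lambda t$-close to $\m$.
\end{corollary}
\begin{proof}
If $s\in V_m\otimes\Omega$ has $\ord_\m s>\lambda tm$, then $\ord_\n s>tm$, and so $s\in\p$.
\end{proof}

\begin{example}\label{ex.Hermitian}
Some hypothesis like Definition~\ref{def.CartierSeries}(c) is needed for what follows. Consider the surface $z_0^{q+1}+\dots+z_3^{q+1}=0$ in $\bP^3$. The tangent plane at a general point cuts out a curve of degree $q+1$ with multiplicity $q$ at that point. So the Seshadri constant of $\sO(1)$ is less than $2$. However, the canonical bundle is $\sO(q-3)$. By adjunction, the minimal degree of a covering family of curves tends to infinity with $q$.
\end{example}

We will also restrict a Cartier series to a subvariety. To do so, we perturb $\phi$ until the subvariety becomes compatible with it, as in Schwede's $F$-adjunction \cite{Schwede}, while keeping track of degrees.

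\begin{lemma}[Restriction]\label{lem.Restriction}
Let $\p\subset A$ be a prime with residue field $\kappa$, and let $W_j$ be the image of $V_j\otimes\Omega$ in $\kappa$. Choose among the $x_i$ a transcendence basis $y=(y_1,\dots,y_f)$ of $\kappa/\Omega$. Suppose that for some $m\geq 1$ there are $s_1,\dots,s_l\in V_m\otimes\Omega$, with $\ord_\p s_i\geq m$, such that $\p$ is a minimal prime of $(s_1,\dots,s_l)$. Set $\rho\coloneqq\dim_\Omega W_{2d+3}$. Then:
\begin{enumerate}
\item $W_{2d+3}$ spans $\kappa$ over $\Omega(y)$.
\item $\dim_\Omega W_q\leq\rho^2q^f$ for all $q\gg0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The main point is the following.
\begin{claim}
For $q\gg0$ there is a nonzero $q^{-1}$-linear map $\psi$ on $\kappa$ such that $\psi(W_{jq})\subset W_{j+d+1}$ for all $j\geq1$.
\end{claim}
\begin{proof}[Proof of claim]
We work in $A_\p$. Choose $a$ with $\p^a\subset(s_1,\dots,s_l)$, and choose generators of $\p$ lying in $V_{m'}\otimes\Omega$ for some $m'$. Let $h_0$ be a monomial in the $s_i$, of maximal degree $\nu$, that is not in $\p^{[q]}$. Then $\nu m<dq$ by Lemma~\ref{lem.Cartier}(c), and $h_0\p^a\subset\p^{[q]}$. Multiplying $h_0$ by a monomial of degree less than $a$ in the generators of $\p$, we find $h\notin\p^{[q]}$ with $h\p\subset\p^{[q]}$. For $q\geq am'$ we have $h\in V_{(d+1)q}\otimes\Omega$. By Lemma~\ref{lem.Cartier}(a), the map $(\phi^e\otimes\tau)(h\cdot-)$ descends to a nonzero map $\psi$ on $\kappa$, which is as required.
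\end{proof}
The field $\kappa$ is finite over $\Omega(y)$, say of degree $\delta$, and has a basis $b_1,\dots,b_\delta$ contained in some $W_{m''}$. Take $q\geq m''$ as in the claim. Let $\mathcal B$ be the family of products $\omega y^\alpha b_i$, where $\omega$ runs through a basis of $\Omega/\Omega^q$ and $0\leq\alpha_j<q$. It lies in $W_{(d+1)q}$ and spans $\kappa$ over $\Omega(y)^q$. As $\psi$ is surjective, $\psi(\mathcal B)\subset W_{2d+2}$ spans $\kappa$ over $\Omega(y)$. This proves (a), and shows that $\delta\leq\rho$.

For (b), consider the map $W_q\to W_{2d+3}^{\oplus\mathcal B}$ given by $w\mapsto(\psi(wb))_{b\in\mathcal B}$. It is injective, because $\psi(w\kappa)=0$ forces $w=0$. It turns multiplication by $\omega^q$ into multiplication by $\omega$, for $\omega\in\Omega$. Therefore
\[
[\Omega:\Omega^q]\dim_\Omega W_q\leq\rho\,|\mathcal B|=\rho\,[\Omega:\Omega^q]\,q^f\delta.\qedhere
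\]
\end{proof}

\section{The Fibration of a Cartier Series}\label{sec.Fibration}

This section is devoted to the following theorem. We let $\dd\subset L\otimes L$ be the kernel of multiplication.

\begin{theorem}\label{thm.Fibration}
For every $d$ there is a constant $C(d)$, independent of $k$, with the following property. Let $V_\bullet$ be a Cartier series on a field $L$ of transcendence degree $d$. Then there is a subfield $k\subset L'\subset L$, algebraically closed in $L$, such that the following hold with $W\coloneqq L'V_{2d+3}$ and $f\coloneqq\trdeg_{L'}L$.
\begin{enumerate}
\item We have $\dim_{L'}W\leq C(d)$ and $L=L'(W)$. Whenever $w_0,\dots,w_f\in W$ and the $w_i/w_0$ $(1\leq i\leq f)$ are algebraically independent over $L'$, we have $[L:L'(w_1/w_0,\dots,w_f/w_0)]\leq C(d)$.
\item $\chi(L')\subset L'$ for every map $\chi$ that preserves $V_\bullet$.
\item If $L'=L$, then $V_m\otimes L\to(L\otimes L)/\dd^{2(d+2)m}$ is surjective for all $m\gg0$.
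\item Let $g$ be a $k$-automorphism of $L$. If there is $v\in L^\times$ with $g(V_m)=v^mV_m$ for all $m$, then $g(L')=L'$.
\end{enumerate}
\end{theorem}

\subsection{Construction of the base}
Let $\Omega$ be algebraically closed of countably infinite transcendence degree over $k$, and let $A=L\otimes\Omega$. A \emph{point} is a $k$-embedding $\xi\colon L\to\Omega$. It defines a maximal ideal $\m_\xi\subset A$ of height $d$, and we write $\ord_\xi$ for $\ord_{\m_\xi}$. The group $\Aut(\Omega/k)$ acts on $A$, preserves each $V_m\otimes\Omega$, and permutes the points transitively.

Let $J_t(\xi)\subset\m_\xi$ be the ideal generated by all $s\in V_m\otimes\Omega$, $m\geq1$, with $\ord_\xi s>tm$. A prime is $t$-close to $\m_\xi$ exactly when it contains $J_t(\xi)$. The condition $s\in\m_\xi^j$ is linear and defined over $\xi(L)$. So $J_t(\xi)$ is generated by those $s$ that lie in $V_m\otimes\xi(L)$.

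Let $c(t)$ be the least height of a prime $\p$ with $J_t(\xi)\subset\p\subset\m_\xi$. It does not depend on $\xi$, it lies in $\{0,\dots,d\}$, and it is non-increasing in $t$.

\begin{setting}\label{set.Constants}
To an integer $t\geq1$ we attach, besides $\lambda=(d+1)(t+1)$, the integers
\begin{gather*}
\rho_0\coloneqq\big((2d+3)t+1\big)^d,\qquad\delta\coloneqq\rho_0^{d+1},\qquad\rho\coloneqq\big((2d+3)\lambda\delta+1\big)^d,\\
M\coloneqq(4d)^{4d}\rho^4,\qquad N=N(t)\coloneqq\lambda\delta M.
\end{gather*}
Note that $N\geq\lambda t$. Put $t_0\coloneqq1$ and $t_{i+1}\coloneqq N(t_i)$. There is $i\leq d$ with $c(t_i)=c(t_{i+1})$. We fix $t\coloneqq t_i$ for the first such $i$, and set $c\coloneqq c(t)=c(N)$ and $f\coloneqq d-c$. All the numbers above are then bounded in terms of $d$.
\end{setting}

\begin{defprop}\label{pro.Base}
For every point $\xi$ there is a unique prime $\p_\xi\subset\m_\xi$ of height $c$ that is $t$-close to $\m_\xi$. It is a minimal prime of $J_N(\xi)$. The set
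\[
L'\coloneqq\{g\in L\mid g\otimes1-1\otimes\xi(g)\in\p_\xi\}
\]
is a subfield that does not depend on $\xi$. It is algebraically closed in $L$ and has transcendence degree $c$ over $k$.
\end{defprop}
\begin{proof}
Let $\p\subset\m_\xi$ be a prime of height $c$ containing $J_t(\xi)$. Since $c(N)=c$ and $J_N(\xi)\subset J_t(\xi)$, it is a minimal prime of $J_N(\xi)$. Let $\Omega_0$ be the algebraic closure of $\xi(L)$ in $\Omega$. Every minimal prime of $J_N(\xi)$ is extended from $L\otimes\Omega_0$, so we may write $\p=\p_0A$. Embedding $\kappa(\p_0)$ into $\Omega$ over $\Omega_0$ gives a point $\eta$ with $\m_\eta\cap(L\otimes\Omega_0)=\p_0$. In particular, $\m_\eta$ contains $\p$ and is $t$-close to $\m_\xi$.

Let $\p'\subset\m_\eta$ be any prime of height $c$ that is $t$-close to $\m_\eta$. By Corollary~\ref{cor.Transitivity}, it contains $J_N(\xi)$, and hence a minimal prime $\mathfrak r$ of $J_N(\xi)$. Since $\mathfrak r$ is extended from $L\otimes\Omega_0$ and contained in $\m_\eta$, we have $\mathfrak r\subset\p\subset\m_\xi$. Thus $\height\mathfrak r\geq c(N)=c$, which forces $\p'=\mathfrak r=\p$. This proves uniqueness for $\eta$, and so for all points by transitivity of $\Aut(\Omega/k)$. It also shows that $\p_\eta=\p_\xi=\p$.

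Clearly $L'$ is a field, and transitivity shows that it is independent of $\xi$. If $g\in L$ is algebraic over $L'$, then its class in the domain $A/\p$ is algebraic over $\Omega$. So that class lies in $\Omega$, and it equals $\xi(g)$. Hence $g\in L'$. As $A/\p$ is a quotient of $L\otimes_{L'}\Omega$, we have $\trdeg_kL'\leq c$.

For the reverse inequality, let $E\subset\Omega$ be the field of definition of the subspace $\p\subset L\otimes\Omega$. An automorphism of $\Omega/k$ that preserves $\p$ fixes $E$ pointwise. By uniqueness, this applies to the automorphisms fixing $\xi(L)$. So every $z\in E$ has a power $z^q=\xi(g)$ with $g\in L$. It also applies to an automorphism $\sigma$ with $\sigma\xi=\eta$, because $\p_\eta=\p_\xi$. Hence $\eta(g)=\xi(g)$, that is, $g\otimes1-1\otimes\xi(g)\in\m_\eta\cap(L\otimes\Omega_0)=\p_0$. Thus $g\in L'$.

We conclude that $\p$ is extended from $L\otimes\Omega_1$, where $\Omega_1$ is the algebraic closure of $\xi(L')$ in $\Omega$. The prime $\m_\xi\cap(L\otimes\Omega_1)$ has height $\trdeg_kL'$ and contains $\p\cap(L\otimes\Omega_1)$, which has height $c$. So $\trdeg_kL'\geq c$.
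\end{proof}

\subsection{Bounding the fibers}
Fix $\xi$ and write $\p\coloneqq\p_\xi$. Through $\xi$, we regard
\[
A'\coloneqq L\otimes L'\ \subset\ A''\coloneqq L\otimes L\ \subset\ A
\]
as subrings; both inclusions are faithfully flat. The prime $\q\coloneqq\p\cap A'$ is the kernel of the multiplication $A'\to L$. It is a maximal ideal of height $c$.

Let $W_m\coloneqq L'V_m\subset L$, which is the image of $V_m\otimes L'$ in $A'/\q$. Choose among the $x_i$ a transcendence basis $y=(y_1,\dots,y_f)$ of $L/L'$. Each $A'/\q^j$ is a finite algebra over the field $L'(y)$, where $L'$ acts through the second factor and $y$ through the first.

\begin{proposition}\label{pro.Fibers}
With notation as above:
\begin{enumerate}
\item $W_{2d+3}$ has dimension at most $\rho$ over $L'$ and spans $L$ over $L'(y)$.
\item $\dim_{L'}W_q\leq\rho^2q^f$ for all $q\gg0$.
\item For all $m\gg0$, the space $V_m\otimes L'$ spans $A'/\q^{Mm/2}$ over $L'(y)$.
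\end{enumerate}
\end{proposition}
\begin{proof}
The scheme $\Spec(L\otimes_{L'}\Omega)$ is irreducible, as $L'$ is algebraically closed in $L$. Comparing transcendence degrees gives $\p=\sqrt{\q A}$. The ideal $\q A$ need not be radical, and we begin by bounding how far it is from being so.

\begin{claim}\label{cla.Degree}
$[L:L'(y)]\leq\delta$.
\end{claim}
\begin{proof}[Proof of claim]
The prime $\p''\coloneqq\p\cap A''$ is $t$-close to $\dd=\m_\xi\cap A''$. By going-down, it is a minimal prime of the ideal generated by all $s\in V_m\otimes L$ with $\ord_\dd s>Nm$. By Proposition~\ref{pro.Harnack}, each such $s$ has $\ord_{\p''}s\geq m$. Take finitely many of them and raise them to powers of a common degree. We see that Lemma~\ref{lem.Restriction} applies to $\p''\subset A''$.

By closeness, the image of $V_{2d+3}\otimes L$ in $\kappa(\p'')$ has dimension at most the length of $A''/\dd^{(2d+3)t+1}$, which is at most $\rho_0$. Hence $[\kappa(\p''):\xi(L)(y)]\leq\rho_0$.

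Inside $\kappa(\p'')$, the two copies of $L'$ coincide, and $L'(y)$ is algebraically closed in $\xi(L)(y)$. So the minimal polynomial over $L'(y)$ of any element of $L$ remains irreducible over $\xi(L)(y)$. It therefore has degree at most $\rho_0$. Let $L_s$ be the separable closure of $L'(y)$ in $L$. Then $[L_s:L'(y)]\leq\rho_0$, and $L^{p^a}\subset L_s$ for some $p^a\leq\rho_0$. Thus $[L:L_s]\leq[L:L^{p^a}]\leq\rho_0^d$.
\end{proof}

The ring $B\coloneqq A/\q A=L\otimes_{L'}\Omega$ is free of rank at most $\delta$ over the domain $L'(y)\otimes_{L'}\Omega$. So it embeds into a local artinian $\Omega(y)$-algebra of dimension at most $\delta$. Hence $\q A$ is $\p$-primary and contains $\p^\delta$. Each $\q^jA$ is $\p$-primary as well, since $A/\q^jA$ is filtered by free $B$-modules. Together with Proposition~\ref{pro.Harnack}, this shows that for $s\in V_m\otimes\Omega$ and $j\geq m$:
\begin{equation}\label{eq.Order}
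\ord_\xi s>\lambda\delta j\quad\Longrightarrow\quad s\in\q^jA.
\end{equation}

Taking $j=m$ in \eqref{eq.Order}, we find that the image $W_m\otimes_{L'}\Omega$ of $V_m\otimes\Omega$ in $B$ has dimension at most $(\lambda\delta m+1)^d$. In particular, $\dim_{L'}W_{2d+3}\leq\rho$.

Taking $j=Mm$, we find that the generators $s\in V_m\otimes\Omega$ of $J_N(\xi)$ lie in $\q^{Mm}A$. Expand them in a basis of $\Omega/L'$. The coefficients lie in $(V_m\otimes L')\cap\q^{Mm}$, and by going-down they generate an ideal having $\q$ as a minimal prime. After taking powers, we obtain $m_1\geq1$ and
\[
s_1,\dots,s_l\in(V_{m_1}\otimes L')\cap\q^{Mm_1}
\]
such that $\q$ is a minimal prime of $\mathfrak s\coloneqq(s_1,\dots,s_l)$. Now Lemma~\ref{lem.Restriction}, applied to $\q\subset A'$, gives (a) and (b).

For (c), consider the finite $L'(y)$-algebra $A'_\q/\mathfrak s$. The $L'(y)$-span of $\bigcup_mV_m$ is a finite-dimensional subalgebra, so it contains the inverses of its units. It thus contains $L\otimes1$, and is the whole algebra. So some $V_{m_0}$ spans $A'_\q/\mathfrak s$. Then $A'_\q/\mathfrak s^j$ is spanned by the products $V_{m_0}s^\alpha$ with $|\alpha|<j$. Since $\mathfrak s^j\subset\q^{Mjm_1}$, the space $V_{m_0+jm_1}\otimes L'$ spans $A'/\q^{Mjm_1}$. Take $j=\lfloor(m-m_0)/m_1\rfloor$, so that $jm_1\geq m/2$ for $m\gg0$.
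\end{proof}

\subsection{Descent of Cartier maps}
Suppose that a Cartier map sent a function on the base to a function $u$ that is non-constant on the fibers. We will show that the series has so much room in the directions of the base that we could multiply one section by $u$ many times without raising its degree. This would make the fibers too large.

\begin{proposition}\label{pro.Compatibility}
If a $q_0^{-1}$-linear map $\chi$ preserves $V_\bullet$, then $\chi(L')\subset L'$.
\end{proposition}
\begin{proof}
Let $g\in L'$ and $u\coloneqq\chi(g)$. It suffices to show that $u$ is algebraic over $L'$. If $c=0$, then $g\in k$ and $uv=\chi(gv^{q_0})\in V_1$ for all $v\in V_1$, so $u$ is algebraic over $k$. Assume from now on that $c\geq1$.

Let $a_1,\dots,a_c$ be a separating transcendence basis of $L'/k$, with Hasse derivatives $\partial^{(\gamma)}$. Set $\eps_i\coloneqq1\otimes a_i-a_i\otimes1$. The completion of $A'$ at $\q$ is $L[[\eps_1,\dots,\eps_c]]$, where $L$ is the first factor. In it, $1\otimes h=\sum_\beta\partial^{(\beta)}(h)\,\eps^\beta$ for $h\in L'$.

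Order $\bN^c$ by degree and then lexicographically. For $m\geq1$ and $\beta\in\bN^c$, define
\[
\sG_m^\beta\coloneqq\big\{w\in L\ \big|\ \text{some }s\in V_m\otimes L'\text{ has the form }w\eps^\beta+(\text{terms with larger exponent})\big\}.
\]
This is an $L'$-subspace of $W_m$, and $\sG_m^\beta\cdot\sG_{m'}^{\beta'}\subset\sG_{m+m'}^{\beta+\beta'}$. Write $\mathbf 1\coloneqq(1,\dots,1)$.

\begin{claim}\label{cla.Operators}
If $\binom{\beta}{\gamma}\neq0$ in $k$, then $\sG_m^\beta\subset\sG_m^{\beta-\gamma}$. Moreover, $\chi\big(\sG_{q_0m}^{q_0\beta+(q_0-1)\mathbf 1}\big)\subset\sG_m^\beta$.
\end{claim}
\begin{proof}[Proof of claim]
The operator $1\otimes\partial^{(\gamma)}$ preserves $V_m\otimes L'$ and acts on $L[[\eps]]$ as the Hasse derivative in $\eps$. This gives the first statement.

For the second, let $\tau$ be the $q_0^{-1}$-linear map on $L'$ that sends $a^{(q_0-1)\mathbf1}$ to $1$ and all other $a^\alpha$ with $0\leq\alpha_i<q_0$ to $0$. Then $\chi\otimes\tau$ maps $V_{q_0m}\otimes L'$ into $V_m\otimes L'$. For $w\in L$ and $0\leq\alpha_i<q_0$, it sends $w\eps^\alpha$ to $\chi(w)$ if $\alpha=(q_0-1)\mathbf 1$ and to $0$ otherwise. So its extension to the completion is
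\[
\sum_\beta w_\beta\eps^\beta\longmapsto\sum_\beta\chi\big(w_{q_0\beta+(q_0-1)\mathbf1}\big)\eps^\beta.\qedhere
\]
\end{proof}

Set $\theta\coloneqq1/(6^d\,d!\,\rho^2)$ and $r\coloneqq\theta M/(2d^2)$. By the choice of $M$,
\begin{equation}\label{eq.r}
r>2^{d+2}\,d!\,\rho^2.
\end{equation}

\begin{claim}\label{cla.Box}
There are a power $q_1$ of $p$, an integer $m\leq2q_1/r$, and $\beta\in\bN^c$ with all $\beta_i\equiv-1\bmod q_1$, such that $\sG_m^\beta\neq0$.
\end{claim}
\begin{proof}[Proof of claim]
The set $\Gamma\coloneqq\{(m,\beta)\mid\sG_m^\beta\neq0\}$ is a semigroup containing $(1,0)$. Write $a_i=v/v'$ with $v,v'\in V_m$. Then $v'\eps_i=v'\otimes a_i-v\otimes1$ lies in $V_m\otimes L'$. Hence $\Gamma$ generates $\bZ^{1+c}$. Let $\Delta$ be as in Theorem~\ref{thm.KK}.

Let $q\gg0$ and $j\coloneqq\lfloor q/2\rfloor\geq q/3$. The algebra $A'/\q^{Mj/2}$ has dimension at least $(Mj/2)^c/c!$ over $L'(y)$. By Proposition~\ref{pro.Fibers}(c), it has a basis taken from $V_j\otimes L'$. Multiply this basis by the monomials in $y$ of degree at most $j$. The products lie in $V_q\otimes L'$, and their images are linearly independent over $L'$. Therefore
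\[
\sum_{|\beta|<Mj/2}\dim_{L'}\sG_q^\beta\ \geq\ \frac{(Mj/2)^c}{c!}\cdot\frac{j^f}{f!}\ \geq\ \frac{(Mq)^c\,q^f}{6^d\,d!}.
\]
Each summand is at most $\rho^2q^f$, by Proposition~\ref{pro.Fibers}(b). So $\Delta\cap[0,M]^c$ contains at least $\theta(Mq)^c$ points of $q^{-1}\bZ^c$. Letting $q\to\infty$, we see that its volume is at least $\theta M^c$.

By Lemma~\ref{lem.Cube}, the interior of $\Delta$ contains a translate $Q$ of $[0,r]^c$. Take $q_1\gg0$ and $m\coloneqq\lceil q_1/r\rceil$. The cube $mQ$ has side at least $q_1$, so it contains a lattice point $\beta$ with all $\beta_i\equiv-1\bmod q_1$. Theorem~\ref{thm.KK} gives $(m,\beta)\in\Gamma$.
\end{proof}

Fix $q_1,m,\beta$ as in Claim~\ref{cla.Box}, and $0\neq w\in\sG_m^\beta$. For $0\leq j<q_1$, consider the nonempty box
\[
\Pi_j\coloneqq\{\gamma\in\bN^c\mid\beta_i-q_1+1\leq\gamma_i\leq\beta_i-j\text{ for all }i\}.
\]
We show by induction on $j$ that $u^jw\in\sG_m^\gamma$ for all $\gamma\in\Pi_j$. For $j=0$, this follows from Claim~\ref{cla.Operators} and Lucas' theorem. Suppose it holds for some $j<q_1-1$, and let $\gamma\in\Pi_{j+1}$. Then $q_0\gamma+(q_0-1)\mathbf1$ is a sum of $q_0$ points of $\Pi_j$. Hence
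\[
g\cdot(u^jw)^{q_0}\in\sG_{q_0m}^{q_0\gamma+(q_0-1)\mathbf1}.
\]
Applying $\chi$ and Claim~\ref{cla.Operators} gives $u^{j+1}w\in\sG_m^\gamma$, which completes the induction. In particular, $w,uw,\dots,u^{q_1-1}w\in W_m$.

Suppose that $u$ is transcendental over $L'$. Then $f\geq1$, and after renumbering we may assume that $u,y_2,\dots,y_f$ are algebraically independent over $L'$. Let $q\gg0$ and $b\coloneqq\lfloor q/(2m)\rfloor$. The space $W_q$ contains $w^bu^jy_2^{\alpha_2}\cdots y_f^{\alpha_f}$ for all $j\leq b(q_1-1)$ and $|\alpha|\leq q/2$. These elements are linearly independent over $L'$. Comparing with Proposition~\ref{pro.Fibers}(b) and letting $q\to\infty$ yields
\[
\rho^2\ \geq\ \frac{q_1-1}{2^f\,(f-1)!\,m}\ \geq\ \frac{r}{2^{d+2}\,d!}.
\]
This contradicts \eqref{eq.r}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.Fibration}]
Part (b) is Proposition~\ref{pro.Compatibility}. If $L'=L$, then $f=0$ and $\q=\dd$. So (c) follows from Proposition~\ref{pro.Fibers}(c), as $M\geq4(d+2)$. In (d), the automorphism $g\otimes1$ carries $J_t(\xi)$ to $J_t(\xi g^{-1})$, and so $\p_\xi$ to $\p_{\xi g^{-1}}$. Hence it preserves $L'$.

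The first sentence of (a) is Proposition~\ref{pro.Fibers}(a). For the second, let $\delta'$ be the degree in question, and let $W^j$ be the $L'$-span of the products of $j$ elements of $W$. Since $1\in W$, the ratios in $W/w_0$ generate $L$ over $L'$. So some $W^{j_0}/w_0^{j_0}$ contains a basis of $L$ over $L'(w_1/w_0,\dots,w_f/w_0)$. It follows that $\dim_{L'}W^{j_0+j}\geq\delta'\binom{j+f}{f}$ for all $j$. As $W^j\subset W_{(2d+3)j}$, Proposition~\ref{pro.Fibers}(b) gives $\delta'\leq d!\,(2d+3)^d\rho^2$.
\end{proof}

\section{Adjunction on Compatible Subfields}\label{sec.Adjunction}

We now produce Cartier series for which the case $L'=L$ of Theorem~\ref{thm.Fibration} cannot occur. This is where global $F$-regularity enters.

\begin{setting}\label{set.X}
Let $X$ be a globally $F$-regular projective variety of dimension $n$ with function field $K$, and let $G$ be a finite group of automorphisms of $X$. Fix an ample Cartier divisor on $X$, and let $\deg$ denote the corresponding degree of Weil divisors.

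A \emph{Cartier map of $X$} is a map $F^e_*\sO_X\to\sO_X$ of $\sO_X$-modules, viewed as a $q^{-1}$-linear map $\chi$ on $K$. For every prime divisor $P$ and $j\in\bZ$, it sends functions with $\ord_P\geq qj$ to functions with $\ord_P\geq j$. A subfield $k\subset L\subset K$ is \emph{compatible} if $\chi(L)\subset L$ for all Cartier maps $\chi$ of $X$.

Fix a $G$-stable compatible subfield $L$ of transcendence degree $d\geq1$. For a Weil divisor $D$ on $X$, set $V(D)\coloneqq H^0(X,\sO_X(D))\cap L$.
\end{setting}

By Hilbert's Theorem 90, there is a nonzero $G$-invariant form $\eta\in\Omega^d_{L/k}$. Let $\mathcal C$ be the Cartier operator on $\Omega^d_{L/k}$ \cite[\S1.3]{BK}, and set $T_e(g)\coloneqq\mathcal C^e(g\eta)/\eta$. Every $q^{-1}$-linear map on $L$ equals $T_e(h\cdot-)$ for a unique $h\in L$.

Let $P\subset X$ be a prime divisor such that $\ord_P$ is nontrivial on $L$. Write $\ord_P|_L=r_Pw_P$, where $w_P$ has value group $\bZ$. The residue field of $w_P$ has transcendence degree $d-1$ over $k$. So its valuation ring is the local ring of a smooth $k$-variety along a divisor \cite[VI, \S14]{ZS}. Choose \'etale coordinates $\pi,z_2,\dots,z_d$ on it, with $\pi$ a uniformizer, and define the \emph{logarithmic order} of a form by
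\[
\alpha_P\Big(h\,\frac{d\pi}{\pi}\wedge dz_2\wedge\dots\wedge dz_d\Big)\coloneqq w_P(h).
\]
Computing $\mathcal C^e$ on monomials in these coordinates shows that, for all $j\in\bZ$,
\begin{equation}\label{eq.LogOrder}
\mathcal C^e\big(\{\alpha_P\geq j\}\big)=\{\alpha_P\geq\lceil j/q\rceil\}.
\end{equation}

\begin{defprop}\label{pro.Canonical}
Set $\gamma_P\coloneqq r_P\,\alpha_P(\eta)-1$ if $\ord_P$ is nontrivial on $L$, and $\gamma_P\coloneqq0$ otherwise. Then $K_L\coloneqq\sum_P\gamma_PP$ is a $G$-invariant Weil divisor on $X$, and $\deg K_L<0$.
\end{defprop}
\begin{proof}
Let $\chi$ be a Cartier map of $X$ with $\chi|_L=T_e(h\cdot-)\neq0$. We claim that
\begin{equation}\label{eq.Effective}
\ord_Ph\geq(q-1)\gamma_P\quad\text{for all }P.
\end{equation}
Both sides vanish if $\ord_P$ is trivial on $L$. Otherwise, set $j\coloneqq\lceil q/r_P\rceil$ and $\alpha\coloneqq\alpha_P(\eta)$. The map $\chi$ sends $\{w_P\geq j\}$ into $\{w_P\geq1\}$. By \eqref{eq.LogOrder}, this means that $j+w_P(h)+\alpha>q\alpha$, that is, $w_P(h)\geq(q-1)\alpha-(j-1)$. Multiplying by $r_P$ and using $r_P(j-1)\leq q-1$ gives \eqref{eq.Effective}.

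Applying \eqref{eq.Effective} to a Frobenius splitting of $X$ shows that $\gamma_P\leq0$ for almost all $P$. On the other hand, $\eta$ is regular at $w_P$ for almost all $P$, and then $\gamma_P\geq r_P-1\geq0$. So $K_L$ is a divisor. It is $G$-invariant because $\eta$ is.

Finally, take $g\in L\smallsetminus k$ with polar divisor $B$ on $X$. Choose $\chi\colon F^e_*\sO_X(B)\to\sO_X$ with $\chi(1)=1$. Both $\chi$ and $\chi(g\cdot-)$ are Cartier maps of $X$. Their restrictions to $L$ are $T_e(h\cdot-)$ and $T_e(hg\cdot-)$, with $h\neq0$. By \eqref{eq.Effective}, the divisors $\Div h-(q-1)K_L$ and $\Div(hg)-(q-1)K_L$ are effective. They are distinct and have the same degree, so that degree is positive.
\end{proof}

\begin{definition}
A Weil divisor $D$ on $X$ is \emph{admissible} if it is $G$-invariant and there are $v_0,\dots,v_d\in V(D)$ such that the $x_i\coloneqq v_i/v_0$ $(1\leq i\leq d)$ form a separating transcendence basis of $L/k$. In that case we set $V_m\coloneqq V(mD)/v_0^m$.
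\end{definition}

\begin{lemma}\label{lem.Admissible}
Admissible divisors exist and have non-negative degree. If $D$ is admissible, then $V_\bullet$ is a Cartier series on $L$, and it is preserved by all Cartier maps of $X$.
\end{lemma}
\begin{proof}
For existence, take an invariant effective divisor dominating the polar divisors of a separating transcendence basis. If $D$ is admissible, then $D_0\coloneqq D+\Div v_0$ is effective and $V_m=V(mD_0)$. In particular, $\deg D\geq0$.

Every $g\in L$ becomes integral over $k[x_1,\dots,x_d]$ after multiplication by a nonzero polynomial in the $x_i$. The product has poles only along $D_0$, so it lies in some $V_m$. This gives Definition~\ref{def.CartierSeries}(b). Every Cartier map of $X$ preserves $V_\bullet$, because $L$ is compatible. For Definition~\ref{def.CartierSeries}(c), use a splitting of $\sO_X\to F_*\sO_X$.
\end{proof}

The next step is the usual way of producing adjoint sections from jets by means of Frobenius; cf.\ Musta\c t\u a--Schwede \cite{MS}.

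\begin{proposition}[Adjunction]\label{pro.Adjunction}
Let $D$ be admissible. Suppose that $V_m\otimes L\to(L\otimes L)/\dd^{2(d+2)m}$ is surjective for all $m\gg0$. Then $D+K_L$ is admissible.
\end{proposition}
\begin{proof}
Write $D=\sum_PD_PP$. Suppose that $\gamma_P<0$. Then $\ord_P$ is nontrivial on $L$, and every element of $L$ is a ratio of two elements of some $V(mD)$. So there are $m$ and $0\neq v\in V(mD)$ with $\ord_Pv>-mD_P$. Taking a product of powers of such sections, we find $m_0\geq0$ and $h\in L^\times$ with $\Div h+K_L+m_0D\geq0$. For $q\gg0$, set $U\coloneqq h\cdot V\big((q-m_0)D\big)$.

\begin{claim}
$T_e(U)\subset V(D+K_L)$.
\end{claim}
\begin{proof}[Proof of claim]
Let $g\in U$ with $T_e(g)\neq0$. If $\ord_P$ is trivial on $L$, then $D_P\geq0=\gamma_P$ and there is nothing to check. Otherwise, $r_P\,\alpha_P(g\eta)=\ord_Pg+\gamma_P+1>-qD_P$. By \eqref{eq.LogOrder}, we get $r_P\,\alpha_P\big(\mathcal C^e(g\eta)\big)>-D_P$. The left-hand side equals $\ord_PT_e(g)+\gamma_P+1$, so $\ord_PT_e(g)\geq-D_P-\gamma_P$.
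\end{proof}

We may assume that $q\geq2m_0$. Then $U\otimes L+\dd^{(d+2)q}=L\otimes L$ by hypothesis. Apply $T_e\otimes T_e$. By Lemma~\ref{lem.Cartier} and the claim,
\[
V(D+K_L)\otimes L+\dd^2=L\otimes L.
\]
Identify $(L\otimes L)/\dd^2$ with $L\oplus\Omega_{L/k}$ through $v\otimes l\mapsto(lv,l\,dv)$. We find $v_0',\dots,v_d'\in V(D+K_L)$ such that the pairs $(v_i',dv_i')$ form a basis. Then the $d(v_i'/v_0')$ with $1\leq i\leq d$ form a basis of $\Omega_{L/k}$, as required.
\end{proof}

\begin{theorem}\label{thm.Tower}
Let $X$ and $G$ be as in Setting~\ref{set.X}, and set $C_n\coloneqq\max_{d\leq n}C(d)$. There is a tower $K=L_0\supsetneq L_1\supsetneq\dots\supsetneq L_\ell=k$ of $G$-stable compatible subfields, with $\ell\leq n$ and $L_{i+1}$ algebraically closed in $L_i$. Moreover, there are $G$-stable $L_{i+1}$-subspaces $W_i\subset L_i$ such that:
\begin{enumerate}
\item $\dim_{L_{i+1}}W_i\leq C_n$, and the ratios of elements of $W_i$ generate $L_i$ over $L_{i+1}$.
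\item If $w_0,\dots,w_f\in W_i$ and the $w_j/w_0$ $(1\leq j\leq f)$ form a transcendence basis of $L_i/L_{i+1}$, then $[L_i:L_{i+1}(w_1/w_0,\dots,w_f/w_0)]\leq C_n$.
\end{enumerate}
\end{theorem}
\begin{proof}
The field $K$ is compatible. Suppose that $L=L_i\neq k$ has been constructed. Choose an admissible divisor $D$ of minimal degree, and let $L'$ be the subfield that Theorem~\ref{thm.Fibration} attaches to the corresponding series $V_\bullet$.

For $g\in G$ we have $g(V_m)=(v_0/g(v_0))^mV_m$, so $L'$ is $G$-stable by Theorem~\ref{thm.Fibration}(d). It is compatible by Theorem~\ref{thm.Fibration}(b) and Lemma~\ref{lem.Admissible}. If $L'=L$, then $D+K_L$ would be admissible by Theorem~\ref{thm.Fibration}(c) and Proposition~\ref{pro.Adjunction}. This is impossible, because $\deg K_L<0$.

So $L'$ has smaller transcendence degree than $L$. We take $L_{i+1}\coloneqq L'$ and $W_i\coloneqq L'\cdot V\big((2d+3)D\big)$.
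\end{proof}

\begin{corollary}
Every $n$-dimensional globally $F$-regular projective variety admits a dominant rational map to $\bP^n$ of degree at most $C_n^n$.
\end{corollary}
\begin{proof}
Take the union over all $i$ of transcendence bases as in Theorem~\ref{thm.Tower}(b).
\end{proof}

\section{The Jordan Property}\label{sec.Jordan}

By a \emph{rational place} of a field containing $k$, we mean a valuation ring of it that contains $k$ and has residue field $k$.

\begin{lemma}\label{lem.Climb}
In the notation of Theorem~\ref{thm.Tower}, let $H\subset G$ be a subgroup that acts on $L_{i+1}$ through a $p'$-group and stabilizes a rational place of $L_{i+1}$. Then $H$ has a subgroup of index at most $C_n\,J'(C_n)\,|G|_p^4$ with the same two properties for $L_i$.
\end{lemma}
\begin{proof}
We may replace $H$ by its image in $\Aut(L_i)$. Let $(O,\n)$ be the given rational place, with valuation $\nu$. Let $\Lambda\subset W_i$ be the $O$-module generated by the $H$-orbit of a basis of $W_i$. It is $H$-stable. It is finitely generated and torsion-free, hence free, of rank at most $C_n$. The group $H$ acts $k$-linearly on $\Lambda/\n\Lambda$. By Theorem~\ref{thm.LP}, we may assume that it does so through an abelian $p'$-group, at the cost of an index $J'(C_n)|G|_p^3$.

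Suppose that $g\in H$ has order prime to $p$ and acts trivially on both $L_{i+1}$ and $\Lambda/\n\Lambda$. By averaging and Nakayama's lemma, it acts trivially on $\Lambda$, and so on $L_i$. Hence the kernel of $H\to\Aut(L_{i+1})\times\GL(\Lambda/\n\Lambda)$ is a $p$-group, while the image is a $p'$-group. By the Schur--Zassenhaus theorem, we may assume that $H$ is a $p'$-group, at the cost of an index $|G|_p$.

Now lift an eigenbasis of $\Lambda/\n\Lambda$ to eigenvectors in $\Lambda$. They form a basis of $W_i$. After renumbering, the ratios $z_j\coloneqq w_j/w_0$ $(1\leq j\leq f)$ of these eigenvectors form a transcendence basis of $L_i/L_{i+1}$. The group $H$ scales each $z_j$ by constants in $k^\times$. Extend $\nu$ to $L_{i+1}(z)$ by sending $\sum_\alpha b_\alpha z^\alpha$ to the lexicographic minimum of the pairs $(\alpha,\nu(b_\alpha))$ with $b_\alpha\neq0$. This defines an $H$-stable rational place. By Theorem~\ref{thm.Tower}(b), it has at most $C_n$ extensions to $L_i$. They are all rational places, as $k$ is algebraically closed. Take the stabilizer of one of them.
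\end{proof}

\begin{theorem}\label{thm.Jordan}
Set $J_n\coloneqq\big(C_n\,J'(C_n)\big)^n$. Let $G$ be a finite group of automorphisms of an $n$-dimensional globally $F$-regular projective variety over $k$. Then $G$ has an abelian $p'$-subgroup, generated by $n$ elements, of index at most $J_n\,|G|_p^{4n}$. If $p\nmid|G|$, then $G$ has a normal subgroup of this kind of index at most $J_n!$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem.Climb} repeatedly, starting from $L_\ell=k$. We obtain a $p'$-subgroup $H\subset G$, of index at most $J_n|G|_p^{4n}$, that stabilizes a rational place of $K$ with valuation $\nu$. By construction, the value group $\Gamma$ is isomorphic to $\bZ^n$. Being finite, $H$ acts trivially on the ordered group $\Gamma$.

For $g\in H$ and $z\in K^\times$, the residue of $g(z)/z$ depends only on $g$ and $\nu(z)$. This defines a homomorphism $H\to\Hom(\Gamma,k^\times)\cong(k^\times)^n$. A nontrivial $g\in H$ has order prime to $p$, so it has an eigenvector $z\in K^\times$ with eigenvalue different from $1$. Hence the homomorphism is injective, and $H$ is abelian and generated by $n$ elements. For the last statement, take the intersection of the conjugates of $H$.
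\end{proof}

\begin{remark}
Toric varieties show that $n$ generators are needed. Also, $F$-splitting alone does not suffice. Following Zarhin \cite{Zarhin}, let $\mathcal L$ be a line bundle of odd prime degree $l\neq p$ on an ordinary elliptic curve. The surface $\bP(\sO\oplus\mathcal L)$ is $F$-split and carries a faithful action of the Heisenberg group of order $l^3$, whose abelian subgroups have index at least $l$. In our proof, the step that fails is the strict inequality $\deg K_L<0$.
\end{remark}

\subsection{Fundamental groups}
We use the following known results.
\begin{enumerate}[label=(\roman*)]
\item Let $R$ be a strictly henselian $F$-finite strongly $F$-regular local ring of dimension at least $2$. The \'etale fundamental group of the complement of a closed subset of codimension at least $2$ in $\Spec R$ is finite of order prime to $p$ \cite[Theorem A]{CRST}.
\item A normal finite local extension of a strongly $F$-regular ring that is \'etale in codimension $1$ is strongly $F$-regular \cite[Theorem 2.7]{Watanabe}.
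\item A normal projective variety is globally $F$-regular if and only if the section ring of one, equivalently every, ample line bundle is strongly $F$-regular \cite{Smith,SS}.
\end{enumerate}

\begin{corollary}\label{cor.SmoothLocus}
Let $X$ be a globally $F$-regular projective variety of dimension $n$. Then $\pi_1^{\textnormal{\'et}}(X_{\mathrm{reg}})$ has an abelian subgroup, generated by $n$ elements, of index at most $J_n$.
\end{corollary}
\begin{proof}
Let $Y$ be the normalization of $X$ in a connected Galois \'etale cover of $X_{\mathrm{reg}}$, with group $G$. Take the cone over $X$ with respect to an ample line bundle, and the cone over $Y$ with respect to its pullback. Their completions form a local Galois extension with group $G$ that is \'etale in codimension $1$. By (i), the order of $G$ is prime to $p$ and bounded independently of $Y$. So we may take $G=\pi_1^{\textnormal{\'et}}(X_{\mathrm{reg}})$. By (ii) and (iii), $Y$ is globally $F$-regular. Apply Theorem~\ref{thm.Jordan} to $Y$.
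\end{proof}

\begin{corollary}\label{cor.Graded}
Let $R=\bigoplus_{i\geq0}R_i$ be a finitely generated strongly $F$-regular graded ring of dimension $n$ with $R_0=k$. Let $\widehat R$ be its completion at the homogeneous maximal ideal.
\begin{enumerate}
\item Theorem~\ref{thm.Jordan} holds for finite groups of graded $k$-automorphisms of $R$.
\item The \'etale fundamental group of the regular locus of $\Spec\widehat R$ has an abelian subgroup, generated by $n$ elements, of index at most $J_n$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (a), adjoin an invariant variable $z$ of degree $1$. Then $\Proj R[z]$ is an equivariant compactification of $\Spec R$. It is globally F-regular by (iii), applied to a Veronese subring.

For (b), we may assume that $n\geq2$. By (i), the group $G$ in question is a finite $p'$-group. Let $(S,\n)\supset(\widehat R,\m)$ be the normalization of $\widehat R$ in the universal cover of the regular locus. It is strongly $F$-regular by (ii). By (a), it suffices to show that $S$ is the completion of a positively graded $k$-algebra on which $G$ acts by graded automorphisms.

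The ring $\widehat R$ is $\bZ/q$-graded, with all $q$-th powers in degree $0$. At each height-$1$ prime $\p$ of $\widehat R$, \'etaleness gives $S_\p=S_\p^q\otimes_{\widehat R_\p^q}\widehat R_\p$. So the grading extends uniquely to $S=\bigcap_\p S_\p$ with all $q$-th powers in degree $0$. These gradings are compatible as $q$ varies, and they commute with $G$. Since $p\nmid|G|$, we have $\n=\{s\in S\mid\Tr(s)\in\m\}$, so $\n$ is homogeneous. Hence the finite-dimensional algebras $S/\n^j$ are compatibly graded by $\bZ_p$.

Lift a homogeneous basis of $\n/\n^2$ to elements $f_1,\dots,f_l\in\n$ that are homogeneous, of degrees $\mu_i\in\bZ_p$, in every $S/\n^j$. The norm of $f_i$ is a nonzero element of $\m$ that is homogeneous of degree $|G|\mu_i$ modulo every $q$. So $|G|\mu_i$ is a positive integer.

Grade $S'\coloneqq k[f_1,\dots,f_l]$ by these integers. Every element of $S$ is a convergent series in the $f_i$. Therefore $S'_j$ is the set of all elements of $S$ that are homogeneous of degree $j/|G|$, and $S=\prod_jS'_j$. Thus $G$ acts on $S'$ by graded automorphisms. Finally, $S'$ is strongly $F$-regular because it is graded and its completion is.
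\end{proof}

The grading was used only to reach a projective variety. In characteristic zero, a Koll\'ar component plays that role for an arbitrary klt singularity \cite{BFMS}. We know of no substitute here, and our results leave the following open.

\begin{question}\label{que.Local}
Does Corollary~\ref{cor.Graded}(b) hold for every complete strongly $F$-regular local ring with residue field $k$?
\end{question}

\begin{thebibliography}{BFMS22}

\bibitem[AI20]{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line bundles}, Adv. Math. \textbf{365} (2020), 107045.

\bibitem[Bir21]{Birkar} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. (2) \textbf{193} (2021), 347--405.

\bibitem[BMS08]{BMS} M.~Blickle, M.~Musta\c t\u a, and K.~E.~Smith, \emph{Discreteness and rationality of $F$-thresholds}, Michigan Math. J. \textbf{57} (2008), 43--61.

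\bibitem[BFMS22]{BFMS} L.~Braun, S.~Filipazzi, J.~Moraga, and R.~Svaldi, \emph{The Jordan property for local fundamental groups}, Geom. Topol. \textbf{26} (2022), 283--319.

\bibitem[BK05]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem[CST18]{CRST} J.~Carvajal-Rojas, K.~Schwede, and K.~Tucker, \emph{Fundamental groups of $F$-regular singularities via $F$-signature}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018), 993--1016.

\bibitem[CS21]{CS} Y.~Chen and C.~Shramov, \emph{Automorphisms of surfaces over fields of positive characteristic}, arXiv:2106.15906.

\bibitem[Eff26]{EffBound} \emph{Effective boundedness of Fano varieties from global $F$-signature}, preprint, arXiv:2612.27458.

\bibitem[EKL95]{EKL} L.~Ein, O.~K\"uchle, and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995), 193--219.

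\bibitem[Hu18]{Hu} F.~Hu, \emph{Jordan property for algebraic groups and automorphism groups of projective varieties in arbitrary characteristic}, arXiv:1804.10946.

\bibitem[HK03]{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional foliations}, Math. Ann. \textbf{325} (2003), 287--297.

\bibitem[KK12]{KK} K.~Kaveh and A.~G.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. (2) \textbf{176} (2012), 925--978.

\bibitem[KZ]{KZ} J.~Koll\'ar and Z.~Zhuang, \emph{Essential dimension of isogenies}, preprint, 2024.

\bibitem[LP11]{LP} M.~J.~Larsen and R.~Pink, \emph{Finite subgroups of algebraic groups}, J. Amer. Math. Soc. \textbf{24} (2011), 1105--1158.

\bibitem[MS14]{MS} M.~Musta\c t\u a and K.~Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. \textbf{358} (2014), 861--878.

\bibitem[Nak03]{Nakamaye} M.~Nakamaye, \emph{Seshadri constants and the geometry of surfaces}, J. Reine Angew. Math. \textbf{564} (2003), 205--214.

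\bibitem[PS16]{PS} Yu.~Prokhorov and C.~Shramov, \emph{Jordan property for Cremona groups}, Amer. J. Math. \textbf{138} (2016), 403--418.

\bibitem[Sch09]{Schwede} K.~Schwede, \emph{$F$-adjunction}, Algebra Number Theory \textbf{3} (2009), 907--950.

\bibitem[SS10]{SS} K.~Schwede and K.~E.~Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. \textbf{224} (2010), 863--894.

\bibitem[Smi00]{Smith} K.~E.~Smith, \emph{Globally $F$-regular varieties: applications to vanishing theorems for quotients of Fano varieties}, Michigan Math. J. \textbf{48} (2000), 553--572.

\bibitem[Wat91]{Watanabe} K.-i.~Watanabe, \emph{$F$-regular and $F$-pure normal graded rings}, J. Pure Appl. Algebra \textbf{71} (1991), 341--350.

\bibitem[Zar14]{Zarhin} Yu.~G.~Zarhin, \emph{Theta groups and products of abelian and rational varieties}, Proc. Edinb. Math. Soc. (2) \textbf{57} (2014), 299--304.

\bibitem[ZS60]{ZS} O.~Zariski and P.~Samuel, \emph{Commutative algebra, Vol.~II}, Van Nostrand, 1960.

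\end{thebibliography}
\end{document}
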